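\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\ot}{\otimes}
\newcommand{\un}{\underline}
\newcommand{\cl}[1]{\llbracket #1\rrbracket}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\Fund}{\mathbf{Fund}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
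\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}

\title{Triple Clasp Formulas in All Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple Lie algebra we give a triple clasp formula for the projection onto the top summand of a tensor product of fundamental representations. The elementary light ladders are indexed by the canonical basis, and the coefficients are matrix entries of an explicit product of rank one operators. At extremal weights this proves the clasp conjecture, previously known in types $A_n$, $C_2$ and $G_2$. We also write the determinant of the local intersection form as a product of quantum integers, for an arbitrary triple of highest weights. This proves Kuperberg's roundness conjecture for trihedron coefficients.
\end{abstract}

\maketitle

\section{Introduction}

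Let $\g$ be a simple Lie algebra. We consider finite dimensional type $1$ modules for $U_q(\g)$ over $\K=\mathbb{Q}(q)$. A tensor product of fundamental modules whose highest weights add up to $\lambda$ contains the irreducible module $V(\lambda)$ exactly once. The projection onto this summand is the \emph{clasp} $C_\lambda$. Tensor products of fundamental modules form the category $\Fund(\g)$ described by webs \cite{Ku,CKM,BERT,BER}, and clasps are the way to reach all other modules from it.

Elias \cite{E} proposed computing $C_{\lambda+\varpi}$ from smaller clasps by a \emph{triple clasp formula}, whose coefficients are inverses of \emph{local intersection forms}. He conjectured a product formula for these forms in type $A$. Bodish found the triple clasp formula in type $C_2$ \cite[Theorem 1.5]{B} and extended the conjecture to extremal weights in all types \cite[Conjecture 3.8]{B}. Since then Bodish and Wu have treated $G_2$ \cite{BW}, and Martin and Spencer have proved the conjecture in type $A$ \cite{MS}. To our knowledge no other type was known. Here we treat all types and all weights, extremal or not, by one argument.

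\subsection{The coefficient in type $A_1$}

The coefficient in Wenzl's formula \cite{W} is usually found by solving a recursion. It can also be found in one step. In the weight $d-1$ space of $V(d)\ot V(1)$, the projection onto the summand $V(d-1)$ is $1-FE/[d+1]$. Apply it to $v_d\ot v_{-1}$. The coefficient of $v_d\ot v_{-1}$ in the result is
\[
1-\frac{q^{-d}}{[d+1]}=q\,\frac{[d]}{[d+1]},
\]
which is Wenzl's coefficient up to normalization. We carry out this computation for general $\g$, with one rank one factor for each positive root.

\subsection{Main results}\label{sec-results}

Let $\Phi\supset\Phi_+$ be the roots and positive roots, $X\supset X_+$ the weights and dominant weights, and $W$ the Weyl group, with longest element $w_0$. Write $\alpha_i$ and $\varpi_i$ for the simple roots and fundamental weights, $\rho=\sum\varpi_i$, and $\hgt$ for height. Short roots have $(\alpha,\alpha)=2$. We abbreviate
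\[
\lambda_\alpha=(\lambda,\alpha^\vee),\qquad q_\alpha=q^{(\alpha,\alpha)/2},\qquad [n]_\alpha=\frac{q_\alpha^n-q_\alpha^{-n}}{q_\alpha-q_\alpha^{-1}},
\]
and use the subscript $i$ when $\alpha=\alpha_i$. Put $\lambda^*=-w_0\lambda$ and $\alpha_{i^*}=\alpha_i^*$. The $\mu$ weight space of $M$ is $M[\mu]$.

Let $B(\nu)$ be the canonical basis of $V(\nu)$. It contains one vector $v_\mu$ for each extremal weight $\mu\in W\nu$. For $b\in B(\nu)$ let $\varepsilon_i(b)$ be the largest $r$ with $b\in F_i^rV(\nu)$. For $\lambda\in X_+$ set
\[
B^\nu_{\lambda,\mu}=\{b\in B(\nu) : \wt b=\mu,\ \varepsilon_i(b)\le\lambda_i\text{ for all }i\}.
\]
This set indexes a basis $\EE_{\lambda,b}$ of $\Hom(V(\lambda)\ot V(\nu),V(\lambda+\mu))$. When $\nu$ is fundamental,
\[
\EE_{\lambda,b}=C_{\lambda+\mu}\circ(\id\ot L_b)\circ(C_\lambda\ot\id),
\]
where the \emph{elementary light ladder} $L_b$ is a morphism of $\Fund(\g)$ that does not depend on $\lambda$. These maps, and a duality $\D$ which turns morphisms upside down, are constructed in Section \ref{sec-clasps}. The local intersection form is the matrix $\kappa^\nu_{\lambda,\mu}$ defined by
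\[
\EE_{\lambda,b}\circ\D\EE_{\lambda,b'}=\kappa^\nu_{\lambda,\mu}(b,b')\,\id_{V(\lambda+\mu)},\qquad b,b'\in B^\nu_{\lambda,\mu}.
\]

Our formula has three ingredients. The first is the symmetric form $\langle\,,\rangle$ on $V(\nu)$ with orthogonal weight spaces, $\langle v_\nu,v_\nu\rangle=1$ and $\langle E_ix,y\rangle=\langle x,F_iy\rangle$. The second is the linear map $\eta$ of $V(\nu)$ with
\[
\eta v_\nu=v_{w_0\nu},\qquad \eta F_i=E_{i^*}\eta,\qquad \eta E_i=F_{i^*}\eta.
\]
The third is an operator $R_i(t):M[s_i\xi]\to M[\xi]$, defined for any module $M$ when $t+\xi_i\ge0$. If $E_iu=0$, $(\wt u)_i=h+j$ and $h-j=\xi_i$, then
\begin{equation}\label{Rdef}
R_i(t)\,F_i^{(h)}u=\prod_{r=1}^{j}\frac{[r-t]_i}{[t+h-j+r]_i}\;F_i^{(j)}u .
\end{equation}
Fix a reduced expression $w_0=s_{i_1}\cdots s_{i_N}$, put $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$, and define
\begin{equation}\label{Rprod}
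R(\lambda)=R_{i_1}(t_1)\cdots R_{i_N}(t_N):M[w_0\mu]\to M[\mu],\qquad t_k=(\lambda+\rho)_{\beta_k}.
\end{equation}
The denominators are $[(\lambda+\mu+\rho)_{\beta_k}+r]_{\beta_k}$ with $r\geq1$, so $R(\lambda)$ is defined whenever $\lambda+\mu\in X_+$.

\begin{thm}\label{main}
Let $\lambda\in X_+$ and let $\varpi$ be a fundamental weight. Then
\begin{equation}\label{triple}
C_{\lambda+\varpi}=C_\lambda\ot\id-\sum_{\mu\ne\varpi}\ \sum_{b,b'\in B^\varpi_{\lambda,\mu}}(-1)^{\hgt(\varpi-\mu)}\,\langle b,R(\lambda)\eta b'\rangle\ \D\EE_{\lambda,b}\circ\EE_{\lambda,b'}.
\end{equation}
More generally, for all $\nu\in X_+$ and $b,b'\in B^\nu_{\lambda,\mu}$,
\begin{equation}\label{inverse}
(\kappa^\nu_{\lambda,\mu})^{-1}(b,b')=(-1)^{\hgt(\nu-\mu)}\,\langle b,R(\lambda)\eta b'\rangle .
\end{equation}
\end{thm}

The coefficients in \eqref{triple} are computed inside the fixed module $V(\varpi)$, with no recursion to solve and no matrix to invert. At an extremal weight they give the conjectured product.

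\begin{thm}[Clasp conjecture]\label{conj}
Let $\lambda,\nu\in X_+$ and $\mu\in W\nu$, with $\lambda+\mu\in X_+$. Then $B^\nu_{\lambda,\mu}=\{v_\mu\}$ and
\[
\kappa^\nu_{\lambda,\mu}=\prod_{\alpha\in\Phi_+,\ \mu_\alpha<0}\frac{[(\lambda+\rho)_\alpha]_\alpha}{[(\lambda+\mu+\rho)_\alpha]_\alpha}.
\]
\end{thm}

At other weights there is still a product formula for the determinant. For $\xi\in X$ let $\chi(\xi)=\Alt(e^{\xi+\rho})/\Alt(e^\rho)$, where $\Alt=\sum_w(-1)^{\ell(w)}w$. Let $*$ be the involution $e^\xi\mapsto e^{-\xi}$ of $\Z[X]$. For $x\in\Z[X]^W$ let $\int x$ be the multiplicity of $\chi(0)$ in $x$. For arbitrary weights put
\[
c_{\lambda,\nu}^{\sigma}=\textstyle\int\chi(\lambda)\chi(\nu)\chi(\sigma)^*.
\]
This is zero or, up to sign, a tensor product multiplicity.

\begin{thm}\label{det}
For all $\lambda,\nu,\sigma\in X_+$, the determinant of $\kappa^\nu_{\lambda,\sigma-\lambda}$ is
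\[
\prod_{\alpha\in\Phi_+}\Bigg(\prod_{0<r<(\lambda+\rho)_\alpha}[r]_\alpha^{\,c_{\lambda-r\alpha,\nu}^{\sigma}}
\prod_{0<r<(\nu+\rho)_\alpha}[r]_\alpha^{\,c_{\lambda,\nu-r\alpha}^{\sigma}}\ 
\prod_{r\ge1}\bigg(\frac{[(\sigma+\rho)_\alpha+r]_\alpha}{[r]_\alpha}\bigg)^{c_{\lambda,\nu}^{\sigma+r\alpha}}\Bigg).
\]
\end{thm}

Several of our tools are old. The operators \eqref{Rdef} come from the dynamical Weyl group of Tarasov, Etingof and Varchenko \cite{EV}, and $R(0)$ is a form of the extremal projector \cite{AST,KT}. Mudrov \cite{M} proved that the shifted extremal projector inverts the contravariant form on the singular vectors of a tensor product. Equation \eqref{inverse} is an exactly normalized version of his theorem, and what we add to it is the link with light ladders and the canonical basis. Extremal projectors also appear in \cite{MS}, through skew Howe duality. The proof of Theorem \ref{det} uses Jantzen's method of comparing Gram determinants \cite{J}, and the result is related to Andersen's sum formula for tilting modules \cite{AK}.

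\begin{remark}
As in \cite[Conjecture 3.8]{B}, our $L_b$ are morphisms of modules, and we do not draw them as webs. Proposition \ref{other} converts our formulas to any other choice of ladders. We do not compute the elementary divisors of $\kappa^\nu_{\lambda,\mu}$, which are also asked for in \cite{BW}.
\end{remark}

\subsection{Applications}

Theorem \ref{det} proves Kuperberg's roundness conjecture, recorded in \cite[Section 1.3]{BW}, and gives the value of the determinant in question (Corollary \ref{round}). Theorem \ref{main} proves the lowest weight recursion of \cite[Conjecture 3.9]{B} (Corollary \ref{recip}). The determinants also decide when \eqref{triple} can be specialized to a root of unity or to positive characteristic (Proposition \ref{special}).

\begin{example}
Let $\g=\mathfrak{sp}_4$ and $\lambda=m\varpi_1+n\varpi_2$. The numbers $(\lambda+\rho)_\alpha$ are $m+1$ and $m+2n+3$ for the short roots, and $n+1$ and $m+n+2$ for the long roots. The only nonextremal basis vector is $b=F_1F_2v_{\varpi_2}$, and $\langle b,b\rangle=[2]$. For $m\ge1$, Corollary \ref{stable} gives
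\[
\kappa^{\varpi_2}_{\lambda,0}=\frac{[m+2][m+2n+4]}{[2][m][m+2n+2]}.
\]
This and Theorem \ref{conj} give the seven values in \cite[Theorem 1.5]{B}, after multiplication by $(-1)^{\hgt(\varpi-\mu)}$. The sign is a choice of duality (Remark \ref{sign}).
\end{example}

\begin{example}
Let $\g$ have type $E_8$ and let $V(\varpi)$ be the adjoint module. Its zero weight space has basis $b_i=F_iv_{\alpha_i}$. Here $\langle b_i,b_j\rangle$ is $[2]$ if $i=j$, is $1$ if $i$ and $j$ are adjacent, and is $0$ otherwise. We have $\eta b_j=b_j$ and
\[
R_i(t)b_j=b_j-\frac{[t]}{[t+1]}\langle b_i,b_j\rangle b_i .
\]
So the weight zero coefficients in \eqref{triple} come from a product of $120$ such $8\times8$ matrices. All the other coefficients are given by Theorem \ref{conj}.
\end{example}

\subsection{Structure of the paper}

Section \ref{sec-clasps} constructs the ladders and proves a triple clasp formula with unknown coefficients. Section \ref{sec-coeffs} computes the coefficients and the determinants, and ends with the consequences for the conjectures of \cite{E,B,BW}.

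\section{Clasps}\label{sec-clasps}

\subsection{Representation theory background}

The algebra $U=U_q(\g)$ has generators $E_i,F_i,K_i^{\pm1}$, and $K_i$ acts on $M[\xi]$ by $q_i^{\xi_i}$. We use the coproduct
\[
\Delta E_i=E_i\ot K_i+1\ot E_i,\qquad \Delta F_i=F_i\ot1+K_i^{-1}\ot F_i,
\]
which is opposite to that of \cite{L}. Let $\A=\Z[q^{\pm1}]$, and let $V^\A(\lambda)=U^-_\A v_\lambda$ be the Weyl lattice for the divided power form of $U$. We use the following facts.

\smallskip
\noindent\textbf{(F1) Canonical bases} \cite[Chapter 14]{L}, \cite{Ka}. The set $B(\nu)$ is an $\A$-basis of $V^\A(\nu)$. It is fixed by the bar involution, which inverts $q$ and commutes with $E_i$ and $F_i$. Each subspace $F_i^rV(\nu)$ is spanned by the basis vectors it contains. For $\mu\in W\nu$ with $\mu_i\ge0$ we have $v_{s_i\mu}=F_i^{(\mu_i)}v_\mu$.

\smallskip
\noindent\textbf{(F2) Forms} \cite[Chapter 19]{L}. On $V(\nu)[\mu]$ put
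\begin{equation}\label{forms}
(x,y)=q^{((\mu,\mu)-(\nu,\nu))/2}\langle x,y\rangle .
\end{equation}
This form is contravariant, meaning that $K_i$ is self-adjoint and $F_i$ has adjoint $q_iK_i^{-1}E_i$. Products of such forms on tensor products are again contravariant. For $b,b'\in B(\nu)$ we have $(b,b')\in\delta_{b,b'}+q^{-1}\Z[q^{-1}]$. Hence all these forms are positive definite when $\K$ is ordered by behavior at $q\to+\infty$.

\smallskip
\noindent\textbf{(F3) Braid operators} \cite[5.2, 5.3.4, Chapter 39]{L}. Let $T_i=T'_{i,1}$, so that
\begin{equation}\label{Tdef}
T_iF_i^{(j)}u=(-1)^jq_i^{j(h+1)}F_i^{(h)}u\qquad\text{if }E_iu=0\text{ and }(\wt u)_i=h+j.
\end{equation}
The $T_i$ are automorphisms of the Weyl lattices and satisfy the braid relations. If $w\alpha_i=\alpha_j$, then $T_wE_i=E_jT_w$. If $E_iu=0$, then $T_i(u\ot v)=T_iu\ot T_iv$.

\smallskip
\noindent\textbf{(F4) Weyl filtrations} \cite[27.1.7, 27.3.3]{L}. Let $M=V(\lambda)\ot V(\nu)$ and $M^\A=V^\A(\lambda)\ot V^\A(\nu)$. List the distinct highest weights of $M$ as $\sigma^1,\sigma^2,\dots$ so that $\sigma^k>\sigma^l$ implies $k<l$. Let $M_k$ be the sum of the first $k$ isotypic components. Then $(M^\A\cap M_k)/(M^\A\cap M_{k-1})$ is a direct sum of copies of $V^\A(\sigma^k)$.

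\smallskip
\noindent\textbf{(F5) The Shapovalov determinant} \cite[Proposition 1.9]{DK}, written in the divided power PBW basis of $U_\A^-$. If $\gamma\geq0$ and $\lambda_i\ge\hgt\gamma$ for all $i$, then the Gram determinant of $V^\A(\lambda)[\lambda-\gamma]$ is, up to a unit of $\A$,
\[
\prod_{\alpha\in\Phi_+}\prod_{r\ge1}\bigg(\frac{[(\lambda+\rho)_\alpha-r]_\alpha}{[r]_\alpha}\bigg)^{P(\gamma-r\alpha)},
\]
where $P$ is Kostant's partition function.

\subsection{Definition and basic properties of clasps}

If $M$ is a tensor product of irreducible modules, let $\wt M$ be the sum of their highest weights. For a morphism $f:M\to M'$ between such products let $f^\dagger$ be its adjoint for the forms $(\,,)$. It is again a morphism, and we set
\begin{equation}\label{Ddef}
\D f=q^{(\wt M-\wt M',\rho)}f^\dagger .
\end{equation}
The exponent is an integer when $f\ne0$. We have $\D^2=\id$, $\D(g\circ f)=\D f\circ\D g$ and $\D(f\ot g)=\D f\ot\D g$. So $\D$ acts on string diagrams by reflection in a horizontal line.

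\begin{remark}\label{sign}
Inserting $(-1)^{\hgt(\wt M-\wt M')}$ in \eqref{Ddef} gives another duality with these properties. It multiplies $\kappa^\nu_{\lambda,\mu}$ by $(-1)^{\hgt(\nu-\mu)}$.
\end{remark}

For a word $\un w$ in the fundamental weights with sum $\lambda$, let $V(\un w)$ be the corresponding tensor product and $v_{\un w}$ the tensor product of the highest weight vectors. Define $\iota_{\un w}:V(\lambda)\to V(\un w)$ by $v_\lambda\mapsto v_{\un w}$, and let $\pi_{\un w}=\D\iota_{\un w}$. Then $\pi_{\un w}\iota_{\un w}=\id$.

\begin{defn}
For words $\un w$ and $\un x$ with sum $\lambda$, the \emph{clasp} $C_\lambda:V(\un w)\to V(\un x)$ is $\iota_{\un x}\pi_{\un w}$.
\end{defn}

This is the unique morphism which sends $v_{\un w}$ to $v_{\un x}$ and kills all lower summands, so it is the clasp of \cite{E,B}. Clasps are closed under composition and under $\D$. From now on we use $\iota$ and $\pi$ to identify the image of each $\lambda$-clasp with $V(\lambda)$.

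\subsection{Elementary light ladders}

The \emph{symbol} of a morphism $f:V(\lambda)\ot V(\nu)\to V(\lambda+\mu)$ is the functional on $V(\nu)[\mu]$ defined by
\[
f(v_\lambda\ot v)=\sym(f)(v)\,v_{\lambda+\mu}.
\]
The next lemma is the quantum form of a classical result of \cite{PRV}.

\begin{lemma}\label{symbol}
If $B^\nu_{\lambda,\mu}\neq\emptyset$, then $\lambda+\mu\in X_+$. For $\lambda+\mu\in X_+$, the symbol identifies $\Hom(V(\lambda)\ot V(\nu),V(\lambda+\mu))$ with the span of the dual basis vectors $b^*$, $b\in B^\nu_{\lambda,\mu}$.
\end{lemma}

\begin{proof}
Let $V=V(\nu)$ and $M=V(\lambda)\ot V$. By complete reducibility, $M/\sum F_iM$ has only dominant weights, and its $\sigma$ weight space is dual to $\Hom(M,V(\sigma))$.

The tensor product of the Verma module of highest weight $\lambda$ with $V$ is free over $U^-$ on $v_\lambda\ot V$. The kernel of its map to $M$ is generated over $U^-$ by the spaces $F_i^{\lambda_i+1}v_\lambda\ot V$. Modulo the image of $F_i$ we have $F_ix\ot v\equiv-K_i^{-1}x\ot F_iv$. Hence $v\mapsto v_\lambda\ot v$ induces an isomorphism
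\[
V\big/\textstyle\sum_iF_i^{\lambda_i+1}V\ \cong\ M\big/\sum_iF_iM .
\]
By (F1), the set $B^\nu_{\lambda,\mu}$ is a basis of the $\mu$ weight space of the left side, and the other canonical basis vectors of weight $\mu$ vanish there.
\end{proof}

For $b\in B^\nu_{\lambda,\mu}$ let $\EE_{\lambda,b}$ be the morphism with symbol $b^*$.

Now let $\nu=\varpi$ be fundamental. Suppose that $L:V(\un u)\ot V(\varpi)\to V(\un u')$ is a morphism, and that the sum of $\un u'$ minus the sum of $\un u$ is $\mu$. Define its symbol by $L(v_{\un u}\ot v)=\sym(L)(v)\,v_{\un u'}$ for $v\in V(\varpi)[\mu]$.

\begin{defn}
Let $b\in B(\varpi)$ have weight $\mu$, and put $\varepsilon(b)=\sum\varepsilon_i(b)\varpi_i$. Choose words $\un u$ and $\un u'$ with sums $\varepsilon(b)$ and $\varepsilon(b)+\mu$. An \emph{elementary light ladder} for $b$ is a morphism $L_b:V(\un u)\ot V(\varpi)\to V(\un u')$ with symbol $b^*$.
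\end{defn}

One exists, by Lemma \ref{symbol} with $\lambda=\varepsilon(b)$. For extremal $\mu$, the weight $\varepsilon(v_\mu)$ is the smallest $\lambda\in X_+$ with $\lambda+\mu\in X_+$, as prescribed in \cite[Section 1.2]{BW}.

\begin{lemma}\label{ladder}
Let $L:V(\un u)\ot V(\varpi)\to V(\un u')$ be as above, and let $\un y$ be a word such that $\un y\,\un u$ has sum $\lambda$. Then
\[
C_{\lambda+\mu}\circ(\id_{\un y}\ot L)\circ(C_\lambda\ot\id)=\sum_{b\in B^\varpi_{\lambda,\mu}}\sym(L)(b)\,\EE_{\lambda,b}.
\]
In particular $\EE_{\lambda,b}=C_{\lambda+\mu}\circ(\id\ot L_b)\circ(C_\lambda\ot\id)$ for every $b\in B^\varpi_{\lambda,\mu}$.
\end{lemma}

\begin{proof}
The map $\id\ot L$ sends $v_{\un y}\ot v_{\un u}\ot v$ to $\sym(L)(v)\,v_{\un y}\ot v_{\un u'}$. So the left side has symbol $\sym(L)$, and Lemma \ref{symbol} applies. For the last claim, a suitable $\un y$ exists because $\lambda-\varepsilon(b)\in X_+$.
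\end{proof}

\subsection{Intersection forms and triple clasp formulas}

\begin{prop}\label{proj}
The matrix $\kappa=\kappa^\nu_{\lambda,\mu}$ is symmetric and positive definite. The projection of $V(\lambda)\ot V(\nu)$ onto its $V(\lambda+\mu)$-isotypic component is
\begin{equation}\label{emu}
e_\mu=\sum_{b,b'\in B^\nu_{\lambda,\mu}}\kappa^{-1}(b,b')\,\D\EE_{\lambda,b}\circ\EE_{\lambda,b'}.
\end{equation}
If $\kappa^{-1}$ is extended by zero to all $b,b'\in B(\nu)$ of weight $\mu$, then
\begin{equation}\label{gram}
\big(v_\lambda\ot b,\ e_\mu(v_\lambda\ot b')\big)=q^{(\nu-\mu,\rho)}\kappa^{-1}(b,b').
\end{equation}
For $\nu=\varpi$ fundamental, $C_{\lambda+\varpi}=C_\lambda\ot\id-\sum_{\mu\ne\varpi}e_\mu$.
\end{prop}

\begin{proof}
Up to a power of $q$, the matrix $\kappa$ is the Gram matrix of the linearly independent vectors $\EE_{\lambda,b}^\dagger v_{\lambda+\mu}$. This gives the first claim. The right side of \eqref{emu} kills the other isotypic components. It fixes the image of each $\D\EE_{\lambda,b}$, and these images span the $V(\lambda+\mu)$-isotypic component. This proves \eqref{emu}, and \eqref{gram} follows from \eqref{Ddef} and the definition of the symbol. Finally, $\sum_\mu e_\mu$ is the identity of $V(\lambda)\ot V(\varpi)$, and $e_\varpi$ is the projection onto the top summand.
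\end{proof}

\begin{prop}\label{other}
Let $L$ be as in Lemma \ref{ladder}, and let $L'$ be a morphism such that $\D L'$ is also as in that lemma, for the same $\lambda$ and $\mu$. Then
\[
C_{\lambda+\mu}(\id\ot L)(C_\lambda\ot\id)(\id\ot L')C_{\lambda+\mu}
=\sum_{b,b'}\sym(L)(b)\,\kappa^\varpi_{\lambda,\mu}(b,b')\,\sym(\D L')(b')\ C_{\lambda+\mu}.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{ladder} to $L$ and to $\D L'$.
\end{proof}

For example, $L$ may be a web in any presentation of $\Fund(\g)$ and $L'$ its mirror image. The symbols do not depend on $\lambda$. So for extremal $\mu$, any other choice of ladder or of flip changes Theorem \ref{conj} by a constant independent of $\lambda$.

\section{Clasp coefficients}\label{sec-coeffs}

\subsection{Deriving the operator formula}

Put $y_k=s_{i_k}\cdots s_{i_1}$. The $k$th factor of \eqref{Rprod} maps $M[y_k\mu]$ to $M[y_{k-1}\mu]$, and $(y_{k-1}\mu)_{i_k}=\mu_{\beta_k}$.

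\begin{lemma}\label{indep}
If $\lambda+\mu\in X_+$, then $R(\lambda):M[w_0\mu]\to M[\mu]$ does not depend on the reduced expression.
\end{lemma}

\begin{proof}
In the notation of \eqref{Tdef}, the operators of \cite[Sections 3.4, 3.5]{EV} are
\[
A_{s_i}(\sigma)F_i^{(j)}u=(-1)^jq_i^{h-j}\prod_{r=1}^j\frac{[\sigma_i+1+r]_i}{[\sigma_i+1-(h-j)-r]_i}\;F_i^{(h)}u .
\]
By \cite[Section 4.1]{EV}, the product $A_{s_{i_N}}(y_{N-1}\cdot\sigma)\cdots A_{s_{i_1}}(\sigma)$ is independent of the reduced expression, where $w\cdot\sigma=w(\sigma+\rho)-\rho$. Take $\sigma=\lambda+\mu$ with all $\lambda_i$ large. Comparison with \eqref{Rdef} shows that this product is $q^{(\mu,2\rho)}R(\lambda)^{-1}$ on $M[\mu]$. This proves the lemma for such $\lambda$. The entries of $R(\lambda)$ are rational functions of the $q^{(\lambda,\alpha_i)}$, regular when $\lambda+\mu\in X_+$, so the general case follows.
\end{proof}

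\begin{lemma}\label{extremal}
For $\sigma\in X_+$, the projection of $M$ onto its $V(\sigma)$-isotypic component acts on $M[\sigma]$ by $R(0)T_{w_0}$.
\end{lemma}

\begin{proof}
Both operators commute with morphisms, so we may take $M=V(\tau)$. By \eqref{Rdef}, the image of $R_i(1)$ lies in $\ker E_i$. By Lemma \ref{indep}, we can make $R_i(1)$ the leftmost factor of $R(0)$ for any $i$. So the image of $R(0)$ is killed by every $E_i$, and it is zero unless $\tau=\sigma$. If $\tau=\sigma$, then $T_{w_0}v_\sigma=v_{w_0\sigma}$ and $R(0)v_{w_0\sigma}=v_\sigma$, since $j=0$ at each step.
\end{proof}

The next lemma shows that tensoring with $V(\lambda)$ shifts the argument of $R$; compare \cite[Section 3]{M}.

\begin{lemma}\label{shift}
Let $V$ be a module, let $\lambda,\lambda+\mu\in X_+$, and let $v\in V[w_0\mu]$. Then
\[
R(0)(v_{w_0\lambda}\ot v)\in v_\lambda\ot R(\lambda)v+\sum_{\xi<\lambda}V(\lambda)[\xi]\ot V .
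\]
\end{lemma}

\begin{proof}
\emph{Rank one.} We fix $i$ and drop it from the notation. On a weight space $M[\xi]$, with $x=t+\xi_i\geq 0$, we claim that
\begin{equation}\label{series}
R_i(t)T_i=\sum_{s\ge0}(-1)^sq^{-s(t-1)}\qbin{x+s}{s}^{-1}F^{(s)}E^{(s)} .
\end{equation}
Indeed, $F^{(s)}E^{(s)}$ acts on the vector $F^{(j)}u$ of \eqref{Tdef} by $\qbin{h+s}{s}\qbin{j}{s}$. So \eqref{series} says that
\[
q^{j(h+1)}\prod_{r=1}^j\frac{[t-r]}{[x+r]}=\sum_{s=0}^j(-1)^sq^{-s(t-1)}\qbin{j}{s}\prod_{r=1}^s\frac{[h+r]}{[x+r]},\qquad x=t+h-j.
\]
This is the $q$-Chu--Vandermonde sum ${}_2\phi_1(Q^{-j},a;c;Q,Q)=a^j(c/a;Q)_j/(c;Q)_j$, with $Q=q^2$, $a=Q^{h+1}$ and $c=Q^{x+1}$.

Now let $Eu=0$ and $(\wt u)_i=m$, and let $S$ be the span of the $F^ru$. For $v'\in V$,
\[
F^{(s)}E^{(s)}(u\ot v')\equiv q^{-sm}\,u\ot F^{(s)}E^{(s)}v'\pmod{FS\ot V}.
\]
The value of $x$ for $t$ and the vector $u\ot v'$ equals its value for $t+m$ and the vector $v'$. So \eqref{series} gives $R_i(t)T_i(u\ot v')\equiv u\ot R_i(t+m)T_iv'$. By (F3), $T_i(u\ot v')=F^{(m)}u\ot T_iv'$. Writing $v''=T_iv'$, we get
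\begin{equation}\label{rankone}
R_i(t)(F^{(m)}u\ot v'')\equiv u\ot R_i(t+m)v''\pmod{FS\ot V}.
\end{equation}

\emph{General rank.} Let $Y_k=U^-v_{y_k\lambda}\subset V(\lambda)$, and let $Y_k'$ be the sum of its weight spaces of weight less than $y_k\lambda$. We show by descending induction on $k$ that
\[
R_{i_{k+1}}(\rho_{\beta_{k+1}})\cdots R_{i_N}(\rho_{\beta_N})(v_{w_0\lambda}\ot v)\in v_{y_k\lambda}\ot R_{i_{k+1}}(t_{k+1})\cdots R_{i_N}(t_N)v+Y_k'\ot V .
\]
The case $k=N$ is trivial, and the case $k=0$ is the lemma.

To pass from $k$ to $k-1$, put $i=i_k$, $u=v_{y_{k-1}\lambda}$ and $m=\lambda_{\beta_k}\ge0$. Then $E_iu=0$ and $v_{y_k\lambda}=F_i^{(m)}u$. So $Y_{k-1}$ contains $Y_k$ and is stable under $E_i$ and $F_i$. Write $Y_{k-1}=S\oplus S'$, where $S$ collects the weights in $y_{k-1}\lambda+\Z\alpha_i$ and $S'$ collects the others. Both summands are stable under $E_i$ and $F_i$, and $S$ is spanned by the $F_i^ru$. Every weight of $S$ is at least $y_k\lambda$, so $Y_k'\subset S'\subset Y'_{k-1}$. Thus $R_i(\rho_{\beta_k})$ sends the error term into $S'\ot V\subset Y'_{k-1}\ot V$. For the main term use \eqref{rankone}, noting that $F_iS\subset Y'_{k-1}$.
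\end{proof}

\begin{lemma}\label{Tw0}
On $V(\nu)[\mu]$ we have $T_{w_0}=(-1)^{\hgt(\nu-\mu)}q^{((\nu,\nu)-(\mu,\mu))/2+(\nu-\mu,\rho)}\,\eta$.
\end{lemma}

\begin{proof}
The two sides agree on $v_\nu$. For $v$ of weight $\mu$, \eqref{Tdef} gives $T_iF_iv=-q^{(\mu,\alpha_i)}E_iT_iv$. Since $T_{w_0}=T_{w_0s_i}T_i$ and $w_0s_i\alpha_i=\alpha_{i^*}$, it follows that
\[
T_{w_0}F_iv=-q^{(\mu,\alpha_i)}E_{i^*}T_{w_0}v.
\]
The scalar in the lemma is also multiplied by $-q^{(\mu,\alpha_i)}$ when $\mu$ is replaced by $\mu-\alpha_i$. Now induct on $\hgt(\nu-\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda+\mu\in X_+$, and let $b,b'\in B(\nu)$ have weight $\mu$. Repeated use of (F3) gives $T_{w_0}(v_\lambda\ot b')=v_{w_0\lambda}\ot T_{w_0}b'$. By \eqref{gram} and Lemmas \ref{extremal} and \ref{shift},
\[
q^{(\nu-\mu,\rho)}\kappa^{-1}(b,b')=\big(v_\lambda\ot b,\ R(0)(v_{w_0\lambda}\ot T_{w_0}b')\big)=\big(b,R(\lambda)T_{w_0}b'\big).
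\]
Substitute \eqref{forms} and Lemma \ref{Tw0}. The powers of $q$ cancel, and \eqref{inverse} remains. Proposition \ref{proj} then gives \eqref{triple}.
\end{proof}

\begin{remark}\label{zero}
The proof shows that \eqref{inverse} holds for all $b,b'\in B(\nu)$ of weight $\mu$, with $\kappa^{-1}$ extended by zero. By positive definiteness, $b\in B^\nu_{\lambda,\mu}$ if and only if $\langle b,R(\lambda)\eta b\rangle\ne0$.
\end{remark}

\subsection{Evaluating the formula}

\begin{proof}[Proof of Theorem \ref{conj}]
By (F1), $\eta v_\mu=v_{w_0\mu}$. The $k$th factor of $R(\lambda)$ sends $v_{y_k\mu}$ to a multiple of $v_{y_{k-1}\mu}$. Write $\beta=\beta_k$ and $t=t_k$. If $\mu_\beta\ge0$, then $j=0$ in \eqref{Rdef} and the multiple is $1$. If $\mu_\beta<0$, then $h=0$ and $j=-\mu_\beta$, and the multiple telescopes:
\[
\prod_{r=1}^j\frac{[r-t]_\beta}{[t-j+r]_\beta}=(-1)^j\frac{[t-j]_\beta}{[t]_\beta}=(-1)^j\frac{[(\lambda+\mu+\rho)_\beta]_\beta}{[(\lambda+\rho)_\beta]_\beta}.
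\]
The sum of all these $j$ is
\[
\tfrac12\sum_{\beta\in\Phi_+}(|\mu_\beta|-\mu_\beta)=\tfrac12\sum_{\beta\in\Phi_+}(\nu-\mu)_\beta=\hgt(\nu-\mu),
\]
so their signs cancel the sign in \eqref{inverse}. Since $\langle v_\mu,v_\mu\rangle=1$, the theorem follows from Remark \ref{zero}.
\end{proof}

The case $\nu=\lambda^*$, $\mu=-\lambda$ will be needed below. It is the quantum Weyl dimension formula
\begin{equation}\label{circle}
\kappa^{\lambda^*}_{\lambda,-\lambda}=\prod_{\alpha\in\Phi_+}\frac{[(\lambda+\rho)_\alpha]_\alpha}{[\rho_\alpha]_\alpha}=\dim_qV(\lambda).
\end{equation}

\begin{lemma}\label{unit}
Suppose $\det\kappa^\nu_{\lambda,\mu}=\pm q^mp$, where $p$ is a product of integer powers of quantum integers $[n]_\alpha$ with $n>0$. Then $\det\kappa^\nu_{\lambda,\mu}=p$.
\end{lemma}

\begin{proof}
The operators $R(\lambda)$ and $\eta$ and the form $\langle\,,\rangle$ commute with the bar involution. By \eqref{inverse}, the determinant is therefore invariant under $q\mapsto q^{-1}$, so $m=0$. It is positive by Proposition \ref{proj}.
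\end{proof}

When all of $V(\nu)[\mu]$ contributes, the determinant has a short expression, of the kind known for Verma modules \cite[Section 6]{EV}. This covers every weight of multiplicity one.

\begin{cor}\label{stable}
Let $\mu$ be a weight of $V(\nu)$, and suppose $B^\nu_{\lambda,\mu}$ is a basis of $V(\nu)[\mu]$. Then
\[
\det\kappa^\nu_{\lambda,\mu}=\frac{1}{\det(\langle b,b'\rangle)_{b,b'\in B^\nu_{\lambda,\mu}}}\prod_{\alpha\in\Phi_+}\prod_{r\ge1}\bigg(\frac{[(\lambda+\mu+\rho)_\alpha+r]_\alpha}{[(\lambda+\rho)_\alpha-r]_\alpha}\bigg)^{\dim V(\nu)[\mu+r\alpha]},
\]
where factors with exponent zero are omitted.
\end{cor}

\begin{proof}
By Lemma \ref{Tw0}, $\det(R(\lambda)\eta)$ is a unit of $\A$ times the product over $k$ of the determinants of $R_{i_k}(t_k)T_{i_k}$ on $V(\nu)[y_{k-1}\mu]$. Put $\beta=\beta_k$ and $p_r=[t_k-r]_\beta/[t_k+\mu_\beta+r]_\beta$. Each eigenvector $F_{i_k}^{(j)}u$ contributes $p_1\cdots p_j$, up to a unit.

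For $r\ge\max(1,-\mu_\beta)$, the eigenvectors with $j\ge r$ span a space of dimension $\dim V(\nu)[\mu+r\beta]$. For $0<r<-\mu_\beta$ they span the whole weight space. In that range the substitution $r\mapsto-\mu_\beta-r$ inverts $p_r$ and preserves $\dim V(\nu)[\mu+r\beta]$. So the range contributes $1$ with either choice of exponents. Now apply \eqref{inverse} and Lemma \ref{unit}.
\end{proof}

\subsection{Determinants for arbitrary weights}

Near the walls $\kappa^{-1}$ is a proper submatrix of the matrix in Remark \ref{zero}, and the last argument fails. We compare Gram determinants of lattices instead.

Let $G=\K^\times/\A^\times$, written additively. Write $\cl{f}$ for the class of $f$, and $\cl r_\alpha$ for the class of $[r]_\alpha$. For a weight graded $\A$-lattice $\Lambda$ with a form, put
\[
J(\Lambda)=\sum_\xi\cl{\text{Gram determinant of }\Lambda[\xi]}\,e^\xi\ \in\ G\ot\Z[X],
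\]
and let $J(\lambda)=J(V^\A(\lambda))$. If $\overline T_i$ is the conjugate of $T_i$ by the bar involution, then \eqref{Tdef} gives $\langle T_ix,\overline T_iy\rangle=\langle x,y\rangle$. Both operators are automorphisms of $V^\A(\lambda)$, so $J(\lambda)$ is $W$-invariant. We may therefore write
\[
J(\tau)=\sum_{\sigma\in X_+}d(\tau,\sigma)\chi(\sigma),
\]
where $d(\tau,\sigma)\in G$ vanishes unless $\sigma<\tau$. The diagram automorphism $i\mapsto i^*$ gives $d(\tau^*,\sigma^*)=d(\tau,\sigma)$.

\begin{lemma}\label{leibniz}
For $\lambda,\nu\in X_+$,
\[
J(\lambda)\chi(\nu)+\chi(\lambda)J(\nu)=\sum_{\sigma\in X_+}\Big(c_{\lambda,\nu}^\sigma J(\sigma)-\cl{\det\kappa^\nu_{\lambda,\sigma-\lambda}}\,\chi(\sigma)\Big).
\]
\end{lemma}

\begin{proof}
We use the notation of (F4). The left side is $J(M^\A)$. Let $\sigma=\sigma^k=\lambda+\mu$ and $\Lambda_k=e_\mu(M^\A\cap M_k)$. Isotypic components are orthogonal, so the filtration gives $J(M^\A)=\sum_kJ(\Lambda_k)$. By (F4) and the uniqueness of contravariant forms, $\Lambda_k$ is isometric to $H\ot V^\A(\sigma)$, where $H=\Lambda_k[\sigma]$. Since $M[\sigma]\subset M_k$, we have $H=e_\mu(M^\A[\sigma])$.

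The coproduct of $F_i^{(n)}$ is $F_i^{(n)}\ot1$ plus terms with lower powers of $F_i$ in the first factor. By induction this gives
\begin{equation}\label{generate}
M^\A=U_\A^-\big(v_\lambda\ot V^\A(\nu)\big).
\end{equation}
In weight $\sigma$ the projection $e_\mu$ kills the image of each $F_i$. So $H$ is spanned by the vectors $e_\mu(v_\lambda\ot b)$. These vanish unless $b\in B^\nu_{\lambda,\mu}$, and by \eqref{gram} the others have Gram matrix $q^{(\nu-\mu,\rho)}(\kappa^\nu_{\lambda,\mu})^{-1}$. Hence $J(\Lambda_k)$ is the term for $\sigma$ on the right side.
\end{proof}

Next we need Jantzen's formula for $J(\tau)$ \cite{J,AK}. We need it as an identity in $G$, that is, at all primes of $\A$ at once, so we include a proof. It rests on the following consequence of the known self-duality of $\Z[X]$ over $\Z[X]^W$ \cite{KL}, which we verify directly.

\begin{lemma}\label{span}
For each $\zeta\in X$ there are finitely many $n_k\in\Z$ and $\gamma_k,\gamma_k'\in X$ such that
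\[
\chi(\zeta)=\sum_kn_k\,\chi(\tau+\gamma_k)\,\chi(\tau+\gamma_k')^*\qquad\text{for all }\tau\in X.
\]
\end{lemma}

\begin{proof}
Let $z_j=e^{\varpi_j}$ and $\chi_i=\chi(\varpi_i)$. In $\Z[X]\ot\Z[X]$ write
\[
\chi_i\ot1-1\ot\chi_i=\sum_jg_{ij}\,(z_j\ot1-1\ot z_j),\qquad \det(g_{ij})=\sum_la_l\ot a_l' .
\]
Apply the ring map $f\ot f'\mapsto f\,w(f')$. If $w\ne1$, the image of $(g_{ij})$ kills the nonzero vector $(z_j-wz_j)_j$, so $\sum a_l\,w(a_l')=0$. If $w=1$, we get
\[
\sum_l a_la_l'=\det(\partial\chi_i/\partial z_j)=e^{-\rho}\Alt(e^\rho),
\]
because $\det(z_j\,\partial\chi_i/\partial z_j)$ is anti-invariant and equals $e^\rho$ plus lower terms. Hence, for $x,y\in\Z[X]$,
\[
\sum_l\Alt(xa_l)\Alt(ya_l')=\sum_ww\big(xye^{-\rho}\Alt(e^\rho)\big)=\Alt(e^\rho)\Alt(xye^{-\rho}).
\]
Take $x=e^{\tau+\zeta+2\rho}$ and $y=e^{-\tau}$, divide by $\Alt(e^\rho)^2$, and expand $a_l$ and $a_l'$ in monomials. The result has the required form, since $\Alt(e^{\gamma-\tau})/\Alt(e^\rho)=(-1)^N\chi(\tau-\gamma-\rho)^*$.
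\end{proof}

\begin{prop}\label{jantzen}
For $\tau\in X_+$,
\begin{equation}\label{sumformula}
J(\tau)=-\sum_{\alpha\in\Phi_+}\ \sum_{0<r<(\tau+\rho)_\alpha}\cl r_\alpha\,\chi(\tau-r\alpha).
\end{equation}
Moreover, the linear map $Z:\Z[X]^W\to G$ with $Z(\chi(\tau))=d(\tau,0)$ for $\tau\in X_+$ satisfies
\begin{gather}
Z\big(\chi(\tau)\chi(\sigma)^*\big)=d(\tau,\sigma)+d(\sigma,\tau)+\delta_{\tau,\sigma}\cl{\dim_qV(\tau)}\qquad(\tau,\sigma\in X_+),\label{star}\\
Z(x)=-\sum_{\alpha\in\Phi_+}\cl{\rho_\alpha}_\alpha\int x\ -\ \sum_{r\ge1}\int x\,\Omega_r,\qquad\text{where }\Omega_r=\sum_{\alpha\in\Phi}\cl r_\alpha e^{r\alpha}.\label{Zformula}
\end{gather}
\end{prop}

\begin{proof}
To get \eqref{star}, apply $\int$ to Lemma \ref{leibniz} with $(\lambda,\nu)=(\tau,\sigma^*)$ and use \eqref{circle}.

Let $d^\circ(\tau,\sigma)$ be the coefficient of $\chi(\sigma)$ in the right side of \eqref{sumformula}, and let $Z^\circ(x)$ be the right side of \eqref{Zformula}. The sum defining $Z^\circ$ is finite because $\chi(\tau)\Omega_r=\sum_{\alpha\in\Phi}\cl r_\alpha\chi(\tau+r\alpha)$. Write $n_\alpha=(\tau+\rho)_\alpha$. We will use the identities
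\begin{equation}\label{two}
\begin{gathered}
\chi(\tau-(n_\alpha-r)\alpha)=-\chi(\tau-r\alpha),\\
|\tau-r\alpha+\rho|^2-|\tau+\rho|^2=(\alpha,\alpha)\,r(r-n_\alpha).
\end{gathered}
\end{equation}
The second shows that $d^\circ(\tau,\sigma)=0$ unless $|\sigma+\rho|<|\tau+\rho|$. The same holds for $d$.

\emph{Step 1: $Z^\circ$ and $d^\circ$ satisfy \eqref{star}.} Both sides are symmetric in $\tau$ and $\sigma$, so assume $|\sigma+\rho|\le|\tau+\rho|$. We have
\[
\sum_{r\ge1}\int\chi(\tau)\chi(\sigma)^*\Omega_r=\sum_{\alpha\in\Phi_+}\sum_{r\ne0}\cl r_\alpha\int\chi(\tau-r\alpha)\chi(\sigma)^* .
\]
A nonzero term requires $|\tau-r\alpha+\rho|=|\sigma+\rho|$. If $|\sigma+\rho|<|\tau+\rho|$, this forces $0<r<n_\alpha$, and the sum is $-d^\circ(\tau,\sigma)$. If the norms are equal, it forces $r=n_\alpha$, and the sum is $-\delta_{\tau,\sigma}\sum_\alpha\cl{n_\alpha}_\alpha$. In both cases \eqref{star} follows.

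\emph{Step 2: $d=d^\circ$ far from the walls.} Fix $\gamma,\gamma'\in X$, and let $\tau=m\rho+\gamma$ and $\sigma=m\rho+\gamma'$ with $m$ large. The element $d(\tau,\sigma)$ is the coefficient of $e^\sigma$ in $J(\tau)\prod_{\alpha\in\Phi_+}(1-e^{-\alpha})$. By (F5), it equals $\cl{n_\alpha-r}_\alpha-\cl r_\alpha$ if $\sigma=\tau-r\alpha$ with $\alpha\in\Phi_+$ and $r\ge1$, and it is zero otherwise.

By \eqref{two}, the right side of \eqref{sumformula} is
\[
\sum_{\alpha\in\Phi_+}\ \sum_{0<r<n_\alpha/2}\big(\cl{n_\alpha-r}_\alpha-\cl r_\alpha\big)\chi(\tau-r\alpha).
\]
If a term contributes to $\chi(\sigma)$, then $r(n_\alpha-r)=O(m)$. Since $n_\alpha-r>n_\alpha/2\ge m/2-O(1)$, the number $r$ is bounded independently of $m$. For large $m$ the weight $\tau-r\alpha$ is then dominant, so it equals $\sigma$. Thus $d(\tau,\sigma)=d^\circ(\tau,\sigma)$.

\emph{Step 3.} By Steps 1 and 2, the maps $Z$ and $Z^\circ$ agree on $\chi(m\rho+\gamma)\chi(m\rho+\gamma')^*$ for fixed $\gamma,\gamma'$ and large $m$. Lemma \ref{span} gives $Z=Z^\circ$. Then \eqref{star} and Step 1 give
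\[
d(\tau,\sigma)+d(\sigma,\tau)=d^\circ(\tau,\sigma)+d^\circ(\sigma,\tau)
\]
for all $\tau,\sigma\in X_+$. The vanishing noted after \eqref{two} now yields $d=d^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
Write $c^\xi=c^\xi_{\lambda,\nu}$ and $n_\alpha=(\sigma+\rho)_\alpha$. The coefficient of $\chi(\sigma)$ in Lemma \ref{leibniz} gives
\[
\cl{\det\kappa^\nu_{\lambda,\sigma-\lambda}}=-\int J(\lambda)\chi(\nu)\chi(\sigma)^*-\int\chi(\lambda)J(\nu)\chi(\sigma)^*+\sum_{\tau\in X_+}c^\tau d(\tau,\sigma).
\]
By \eqref{sumformula}, the first two terms are the classes of the first two products in the theorem. By \eqref{star}, the third term is
\[
Z\big(\chi(\lambda)\chi(\nu)\chi(\sigma)^*\big)-\sum_{\tau\in X_+}d(\sigma,\tau)c^\tau-c^\sigma\cl{\dim_qV(\sigma)}.
\]
By \eqref{Zformula}, \eqref{sumformula} and \eqref{circle}, this equals
\[
\sum_{\alpha\in\Phi_+}\Big(-\sum_{r\ne0}\cl r_\alpha c^{\sigma-r\alpha}+\sum_{0<r<n_\alpha}\cl r_\alpha c^{\sigma-r\alpha}-\cl{n_\alpha}_\alpha c^\sigma\Big).
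\]
Since $c^{\sigma-(n_\alpha+r)\alpha}=-c^{\sigma+r\alpha}$, the expression in parentheses is $\sum_{r\ge1}(\cl{n_\alpha+r}_\alpha-\cl r_\alpha)c^{\sigma+r\alpha}$. This proves the theorem up to a unit of $\A$, and Lemma \ref{unit} removes the unit.
\end{proof}

Now let $\Bbbk$ be a field with a ring map $\A\to\Bbbk$, and let $V^\Bbbk(\lambda)=\Bbbk\ot_\A V^\A(\lambda)$ be the Weyl module.

\begin{prop}\label{special}
Suppose that $V^\Bbbk(\lambda)$ and $V^\Bbbk(\varpi)$ are simple, and that $V^\Bbbk(\lambda+\mu)$ is simple for each $\mu\neq\varpi$ with $B^\varpi_{\lambda,\mu}\ne\emptyset$. Then the matrices $\kappa^\varpi_{\lambda,\mu}$ specialize to $\Bbbk$. The module $V^\Bbbk(\lambda+\varpi)$ is simple if and only if all their determinants are nonzero in $\Bbbk$, and in that case \eqref{triple} holds over $\Bbbk$.
\end{prop}

\begin{proof}
Let $\mathcal O$ be the localization of $\A$ at the kernel of $\A\to\Bbbk$. The radical of the form on a Weyl module is its maximal submodule. So $V^\Bbbk(\tau)$ is simple if and only if $\mathcal O\ot V^\A(\tau)$ is its own dual lattice, that is, if and only if $J(\tau)$ vanishes modulo $\mathcal O^\times$. In that case the $\tau$-clasps are defined over $\mathcal O$.

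By \eqref{generate}, the functional $x\mapsto(\EE_{\lambda,b}x,v_{\lambda+\mu})$ takes values in $\A$ on $M^\A$. By contravariance, $\EE_{\lambda,b}$ maps $M^\A$ into the dual lattice of $V^\A(\lambda+\mu)$. Hence $\EE_{\lambda,b}$, $\D\EE_{\lambda,b}$ and $\kappa^\varpi_{\lambda,\mu}$ are defined over $\mathcal O$ for $\mu\ne\varpi$, while $\kappa^\varpi_{\lambda,\varpi}=1$. Modulo $\mathcal O^\times$, Lemma \ref{leibniz} reads
\[
J(\lambda+\varpi)=\sum_\mu\cl{\det\kappa^\varpi_{\lambda,\mu}}\,\chi(\lambda+\mu).
\]
This gives the equivalence. When the determinants are units, every term of \eqref{triple} is defined over $\mathcal O$.
\end{proof}

\subsection{Relation to the conjectures of Elias, Bodish and Kuperberg}

The product in \cite[Conjecture 3.8]{B} and \cite[Conjecture 1.4]{BW} runs over the positive roots made negative by the shortest $w\in W$ with $w\mu$ dominant. These are exactly the $\alpha\in\Phi_+$ with $\mu_\alpha<0$. So Theorem \ref{conj} proves that conjecture, with the ladders $L_{v_\mu}$ and the duality $\D$. Equation \eqref{inverse} extends it to all weights, as asked for at the end of \cite{B}.

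We turn to the recursion in \cite[Conjecture 3.9]{B}. Let $\omega:V(\nu)\to V(\nu^*)$ be the linear map with $\omega v_\nu=v_{-\nu}$, $\omega E_i=F_i\omega$ and $\omega F_i=E_i\omega$. It preserves $\langle\,,\rangle$, commutes with $\eta$, and maps $B(\nu)$ onto $B(\nu^*)$ \cite[21.1.2]{L}.

\begin{cor}\label{recip}
Let $\lambda,\nu,\lambda+\mu\in X_+$. Then $\omega$ identifies $B^\nu_{\lambda,\mu}$ with $B^{\nu^*}_{\lambda+\mu,-\mu}$, and
\[
\kappa^{\nu^*}_{\lambda+\mu,-\mu}=\frac{\dim_qV(\lambda+\mu)}{\dim_qV(\lambda)}\,\kappa^\nu_{\lambda,\mu}.
\]
Consequently, summing over those $\mu$ with $B^\nu_{\lambda,\mu}\neq\emptyset$,
\[
\kappa^{\nu^*}_{\lambda+\nu,-\nu}=\dim_qV(\nu)-\sum_{\mu\ne\nu}\tr\Big(\kappa^{\nu^*}_{\lambda+\mu,-\mu}\,(\kappa^\nu_{\lambda,\mu})^{-1}\Big).
\]
\end{cor}

The second formula is the conjectured recursion. Traces replace quotients when there are multiplicities, and the term $\mu=\nu$ is left out, as it is in the $C_2$ recursions of \cite{B}.

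\begin{proof}
The map $\omega$ exchanges $h$ and $j$ in \eqref{Rdef}. Replacing $(\lambda,\mu)$ by $(\lambda+\mu,-\mu)$ exchanges the positive integers $t$ and $x=t+h-j$. We have
\[
\prod_{r=1}^h\frac{[r-x]}{[t+r]}=(-1)^{h-j}\frac{[t]}{[x]}\prod_{r=1}^j\frac{[r-t]}{[x+r]}.
\]
Indeed, both sides vanish if $t\le j$. Otherwise write them with quantum factorials, and use $t-j=x-h$ and $t+h=x+j$. Multiplying over the positive roots gives, on $V(\nu)[w_0\mu]$,
\[
R(\lambda+\mu)\,\omega=(-1)^{\sum_{\alpha\in\Phi_+}\mu_\alpha}\,\frac{\dim_qV(\lambda)}{\dim_qV(\lambda+\mu)}\ \omega\,R(\lambda).
\]
Since $\sum_{\alpha\in\Phi_+}\mu_\alpha=\hgt(\nu^*+\mu)-\hgt(\nu-\mu)$, the first assertion follows from \eqref{inverse} and Remark \ref{zero}.

The trace for $\mu$ is therefore $c_{\lambda,\nu}^{\lambda+\mu}\dim_qV(\lambda+\mu)/\dim_qV(\lambda)$. The sum of these numbers over all $\mu$ is $\dim_qV(\nu)$, and the term $\mu=\nu$ is $\kappa^{\nu^*}_{\lambda+\nu,-\nu}$.
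\end{proof}

Finally, let $M=V(\lambda)\ot V(\nu)\ot V(\sigma^*)$ for arbitrary $\lambda,\nu,\sigma\in X_+$. The \emph{trihedron coefficients} are the entries of the composition pairing between $\Hom(M,\K)$ and $\Hom(\K,M)$. Kuperberg conjectured that its determinant in dual canonical bases is \emph{$q$-round}, that is, a quotient of products of quantum integers \cite[Section 1.3]{BW}.

We recall the bases. The module $M$ has a canonical basis, and the nonzero images of its elements form a basis of the coinvariants \cite[27.2.5, 27.3]{L}. The dual canonical basis $\{g\}$ of $\Hom(M,\K)$ is dual to this one, and $\{\D g\}$ is the corresponding basis of $\Hom(\K,M)$.

\begin{cor}[Roundness conjecture]\label{round}
In these bases the matrix of trihedron coefficients is $\dim_qV(\sigma)\cdot\kappa^\nu_{\lambda,\sigma-\lambda}$. Its determinant is $(\dim_qV(\sigma))^{c_{\lambda,\nu}^\sigma}$ times the product in Theorem \ref{det}. In particular it is $q$-round.
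\end{cor}

\begin{proof}
Let $\mathrm{ev}=\EE_{\sigma,v_{-\sigma}}:V(\sigma)\ot V(\sigma^*)\to\K$. For $b\in B^\nu_{\lambda,\sigma-\lambda}$ put
\[
g_b=\mathrm{ev}\circ(\EE_{\lambda,b}\ot\id),\qquad m_b=v_\lambda\ot b\ot v_{-\sigma}.
\]
Then $g_b(m_{b'})=\delta_{b,b'}$. There are $c^\sigma_{\lambda,\nu}$ indices $b$, so the $m_b$ give a basis of the coinvariants and the $g_b$ are the dual basis.

For our coproduct the quasi-$R$-matrix is $1$ plus terms which raise the weight of the left factor and lower that of the right factor. Since $v_\lambda$ is a highest and $v_{-\sigma}$ a lowest weight vector, $m_b$ is fixed by the bar involution of $M$. It is a tensor product of canonical basis vectors, so it belongs to the canonical basis of $M$. Hence $\{g_b\}$ is the dual canonical basis. By \eqref{circle},
\[
g_b\circ\D g_{b'}=\kappa^\nu_{\lambda,\sigma-\lambda}(b,b')\ \mathrm{ev}\circ\D\mathrm{ev}=\kappa^\nu_{\lambda,\sigma-\lambda}(b,b')\dim_qV(\sigma).
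\]
Now apply Theorem \ref{det}, and note that $[n]_{q^d}=[nd]_q/[d]_q$.
\end{proof}

\begin{remark}
In \cite{BW} the passage between invariants and coinvariants uses isomorphisms $V(\tau)^*\cong V(\tau^*)$ in place of $\D$. Normalize these so that extremal vectors pair to units of $\A$. The resulting bases then span the same $\A$-lattices as ours, namely the invariant functionals which are integral on the product of the Weyl lattices, and their adjoints. So that convention can change the determinant only by a factor $\pm q^m$.
\end{remark}

\end{document}
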